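# Stable rank one, weak cancellation, and crossed products by finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The crossed product of a simple unital C\*-algebra of stable rank one by an arbitrary action of a finite group has stable rank one. This solves a problem of Phillips, and the same holds for every extension of finite Watatani index. The proof rests on a criterion of independent interest: a simple C\*-algebra has stable rank one if and only if its Cuntz semigroup has weak cancellation. We also construct a symmetry of a nonsimple unital AF algebra whose crossed product has stable rank two, which answers a question of Blackadar in the negative.

## 1. Introduction

Blackadar asked whether the crossed product of an AF algebra by a finite group has stable rank one [Bl, Question 8.2.3]. Phillips posed the following problem [GKPT, Problem 10.2.6].

> Let $A$ be a simple unital C\*-algebra of stable rank one, and let a finite group $G$ act on $A$. Does $A\rtimes G$ have stable rank one?

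### Previous results

Let $A$ and $G$ be as in Phillips's problem.

* Jeong, Osaka, Phillips and Teruya proved that $\operatorname{sr}(A\rtimes G)\le |G|$ [JOPT].
* If $A$ has property (SP), then $A\rtimes G$ has cancellation of projections [JOPT] and stable rank at most two (Osaka and Teruya [OT]).
* The answer is positive for actions with the tracial Rokhlin property on separable algebras (Fan and Fang [FF]). Under further hypotheses on $A$, it is positive for the weak tracial Rokhlin property [WTR].
* The answer is positive when $A$ is separable, nuclear and $\mathcal Z$-stable. Osaka [Os] proved this under conditions on the traces. The recent theorem on equivariant $\mathcal Z$-stability [EZ], combined with [R2], removes those conditions.

Stable rank one implies weak cancellation in the Cuntz semigroup (Rørdam and Winter [RW]). In the other direction, Toms [To] showed that cancellation of projections does not imply stable rank one for simple algebras. Lin [Li] proved that separable finite simple pure algebras have stable rank one. Thiel [T2] recently proved that unital simple non-elementary algebras with strict comparison *by traces* are pure.

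### New results

**Theorem A.** *Let $A\subseteq B$ be a unital inclusion of C\*-algebras with a conditional expectation $B\to A$ of finite Watatani index. If one of the two algebras is simple and has stable rank one, then the other has stable rank one.*

*In particular, if $A$ is simple and unital with stable rank one, and $\alpha$ is any action of a finite group $G$ on $A$, then $A\rtimes_\alpha G$ and $A^\alpha$ have stable rank one.*

There is no assumption on the action or on the depth of the inclusion. Nuclearity, comparison and the existence of projections are not assumed either.

Write $\tilde B$ for $B$ if $B$ is unital, and for its unitization otherwise. Call $B$ *finite* if every isometry in $\tilde B$ is unitary. The Cuntz semigroup $\operatorname{Cu}(B)$ has *weak cancellation* if $x+z\ll y+z$ implies $x\le y$.

**Theorem B.** *For a simple non-elementary C\*-algebra $B$, the following are equivalent.*

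1. *$B$ has stable rank one.*
2. *$\operatorname{Cu}(B)$ has weak cancellation.*
3. *$B$ is finite, and for every nonzero $c\in B_+$ there is a nonzero $p\in B_+$ such that*
$$[c]\le [p]+z\ \Longrightarrow\ [p]\le z\qquad\text{for all } z\in\operatorname{Cu}(B).\tag{$*$}$$

Thus the Cuntz semigroup detects stable rank one among simple C\*-algebras.

**Corollary C.** *A simple C\*-algebra $B$ has stable rank one in each of the following cases.*

* *(a) The stable ranks of its hereditary subalgebras are bounded.*
* *(b) It has almost stable rank one in the sense of Robert [Ro]: every hereditary subalgebra $D$ lies in the closure of the invertible elements of $\tilde D$.*
* *(c) It is finite and $\operatorname{Cu}(B)$ is almost unperforated.*

For separable unital algebras whose quasitraces are traces, (c) follows from [T2] and [Li]. Our proof needs no hypothesis on quasitraces.

Simplicity cannot be dropped from Theorem A, even for AF algebras. The earlier example [Bl, Example 8.2.1] is an action on $C[0,1]\otimes M_{2^\infty}$, which is not AF.

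**Theorem D.** *There is an action $\alpha$ of $\mathbb Z/2$ on a separable unital AF algebra $A$ such that $A\rtimes_\alpha\mathbb Z/2$ and $A^\alpha$ have stable rank two.*

### The method and its sources

Our method has a parallel in the tracial Rokhlin property *with comparison* of Mohammadkarimi and Phillips [MP, Definition 2.2]. They do not merely require an error projection to be small in $A$. It must be small in both algebras of the inclusion $A^\alpha\subseteq A$, and it must be subequivalent to its own complement. Both requirements have analogues here, without any Rokhlin towers.

Condition $(*)$ resembles the second requirement, but is formulated for positive elements and inside an arbitrary hereditary subalgebra. For $c=1$ it implies that every projection $q\precsim p$ satisfies $q\precsim 1-q$, which is the property in [MP, Question 2.8]. Theorem B says that the hereditary form of this property characterizes stable rank one. For the first requirement, Lemma 5.1 transfers smallness across any inclusion of finite index. It plays the role of [MP, Proposition 2.5].

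Section 3 combines Rørdam's reduction to zero divisors [R1] with the cancellation of one small summand at a time. For modules and projections, that kind of cancellation goes back to Warfield [Wa], Blackadar and Goodearl (see [JOPT]). We apply it to invertible matrices that implement a polar decomposition. The relation to be preserved is then exact, so the norms of these matrices never need to be controlled.

## 2. Preliminaries

For $a\in B_+$ put $\operatorname{her}(a)=\overline{aBa}$. For $c,p\in B_+$ we have $\overline{cBp}=\overline{cB}\cap\overline{Bp}$. The set $1+B\subseteq\tilde B$ equals $B$ when $B$ is unital. Polar decompositions $x=v|x|$ are taken in the bidual, and $vf(|x|)\in C^*(x)$ whenever $f$ is continuous with $f(0)=0$.

We use the following standard facts; see [GP] and [Ri].

**(F1)** For positive elements, $\|a-b\|<\varepsilon$ implies $(a-\varepsilon)_+\precsim b$. If $a\precsim b$ and $\varepsilon>0$, there is $x$ with $x^*x=(a-\varepsilon)_+$ and $xx^*\in\operatorname{her}(b)$. Also $[a+b]\le[a]+[b]$ and $[(a-\varepsilon)_+]\ll[a]$.

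**(F2)** (Glimm's lemma.) Let $D$ be a nonzero hereditary subalgebra of a simple non-elementary C\*-algebra, and let $n\ge1$. There are $x_1,\dots,x_n\in D$ and a nonzero $q\in D_+$ with $x_i^*x_j=\delta_{ij}q$. If $D=\operatorname{her}(c)$, then $n[q]\le[c]$.

**(F3)** Stable rank one passes to matrix algebras, hereditary subalgebras, quotients and finite direct sums. It excludes infinite projections.

**(F4)** If $B$ has stable rank one, then $\operatorname{Cu}(B)$ has weak cancellation [RW, Theorem 4.3], [GP, Theorem 10.3].

**Lemma 2.1.** *If $B$ is simple and not finite, there are a nonzero projection $q\in B$ and $k\ge 1$ such that the unit of $M_k(qBq)$ is infinite.*

*Proof.* Let $v\in\tilde B$ be a nonunitary isometry. Then $q=1-vv^*$ is a nonzero projection in $B$, and its class in $K_0(B)$ is zero. The inclusion of the full corner $qBq$ induces an isomorphism on $K_0$. Hence $q^{\oplus k}$ is equivalent to $q^{\oplus(k-1)}$ for some $k$. ∎

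## 3. A criterion for stable rank one

**Definition 3.1.** For $c,p\in B_+$, write $p\lhd c$ if for every $t\in\overline{cBp}$ and $\varepsilon>0$ there are $t'\in\overline{cBp}$ and $s\in B$ with
$$\|t-t'\|<\varepsilon\qquad\text{and}\qquad\|p-st'\|<\varepsilon .$$

Replacing $s$ by $sc^{1/k}$ for large $k$, we may always take $s\in\overline{Bc}$. We also have
$$p\lhd x^*x\ \Longrightarrow\ p\lhd xx^*. \tag{3.1}$$
Indeed, let $x=v|x|$. Left multiplication by $v$ is an isometry of $\overline{x^*xBp}$ onto $\overline{xx^*Bp}$. For $s\in\overline{Bx^*x}$ we have $sv^*\in B$ and $(sv^*)(vt')=st'$.

**Proposition 3.2.** *Let $B$ be a C\*-algebra. Let $p,c,d\in B_+$ be such that $p$ is full, $p\lhd c$ and $dc=c$. Then every $x\in 1+B$ with $dx=xd=0$ is a limit of invertible elements of $\tilde B$.*

*Proof.* Fix $0<\varepsilon<1$, write $x=v|x|$, and put
$$a=(|x|-\varepsilon)_+,\qquad y=va .$$
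Then $\|x-y\|\le\varepsilon$. It suffices to find an invertible $g\in\tilde B$ with $ga=y$, because then $y=\lim_{\delta\downarrow0}g(a+\delta)$.

Define closed right ideals of $B$ by
$$J_1=\{b\in B: cb=0\},\qquad J_2=\overline{cB},\qquad J_i=\overline{pB}\quad(i\ge3).$$
For $n\ge2$, let $K_n$ be the C\*-subalgebra of $M_n(B)$ consisting of the matrices whose $(i,j)$ entry lies in $J_i\cap J_j^*$. Let $\xi_n$ and $\eta_n$ be the columns $(a,0,\dots,0)^{\mathsf T}$ and $(y,0,\dots,0)^{\mathsf T}$ of length $n$. Consider the following statement.

> $(S_n)$ There is $T\in1+K_n$, invertible in $M_n(\tilde B)$, with $T\xi_n=\eta_n$.

*Step 1: $(S_n)$ holds for some $n$.* Put $w=v\min(1,|x|/\varepsilon)$ and $k=1-d$. Both lie in $1+B$, and
$$wa=y,\qquad w^*y=a,\qquad ky=y .$$
Since $c=cd=dc$, the element $c$ annihilates each of $a$, $w$, $w^*$ and $k$ on both sides. Define an invertible matrix
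$$H=\begin{pmatrix}1&0\\-k&1\end{pmatrix}\begin{pmatrix}1&k-w^*\\0&1\end{pmatrix}\begin{pmatrix}1&0\\w&1\end{pmatrix}.$$
Its factors, from right to left, act on columns by
$$\binom a0\mapsto\binom ay\mapsto\binom yy\mapsto\binom y0 .$$
With $m=k-w^*\in B$, we have
$$H-1=\begin{pmatrix}mw&m\\ w-k-kmw&-km\end{pmatrix}\in M_2(J_1\cap J_1^*).$$

Since $p$ is full, finite sums $\sum r_i^*r_i$ with $r_i\in pB$ are dense in $B_+$. Approximating a suitable member of an approximate unit of $B$, we find such a sum $e=\sum_{i=3}^n r_i^*r_i$ for which $1+(H-1)\operatorname{diag}(1,e)$ is close enough to $H$ to be invertible.

Let $R$ be the $n\times2$ matrix with columns $(1,0,\dots,0)^{\mathsf T}$ and $(0,0,r_3,\dots,r_n)^{\mathsf T}$, so that $R^*R=\operatorname{diag}(1,e)$. Put
$$T=1+R(H-1)R^*\in1+K_n .$$
This matrix is invertible because $1+(H-1)R^*R$ is. Moreover,
$$T\xi_n=\xi_n+R(H-1)\binom a0=\xi_n+R\binom{y-a}0=\eta_n .$$

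*Step 2: if $n\ge3$, then $(S_n)$ implies $(S_{n-1})$.* Let $T$ witness $(S_n)$. Then $t=T_{2n}\in\overline{cBp}$, and $T_{nn}=1+h$ with $h\in\operatorname{her}(p)$. Choose $b\in B$ with $\|h-pbp\|<1/2$. Since $p\lhd c$, there are $t'\in\overline{cBp}$ and $s\in\overline{Bc}$ with
$$\|t-t'\|<\|T^{-1}\|^{-1},\qquad \|pb\|\,\|p-st'\|<1/2 .$$

Let $T'$ be $T$ with its $(2,n)$ entry replaced by $t'$. Then $T'\in1+K_n$ is invertible. We still have $T'\xi_n=\eta_n$, since the last entry of $\xi_n$ is zero.

Put $s_0=pbs\in J_n\cap J_2^*$ and $T''=(1-s_0\otimes e_{n2})T'$. Then $T''\in1+K_n$ is invertible. We have $T''\xi_n=\eta_n$, since the second entry of $\eta_n$ is zero. The $(n,n)$ entry of $T''$ is $\tau=1+h-s_0t'$, which is invertible because $\|h-s_0t'\|<1$.

Separate the last row and column, and form the Schur complement:
$$T''=\begin{pmatrix}T_0&\beta\\ \gamma&\tau\end{pmatrix},\qquad S=T_0-\beta\tau^{-1}\gamma .$$
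Then $S$ is invertible. It lies in $1+K_{n-1}$, because $\beta_i\in J_i$ and $\gamma_j\in J_j^*$. The equation $T''\xi_n=\eta_n$ says that $T_0\xi_{n-1}=\eta_{n-1}$ and $\gamma\xi_{n-1}=0$. Hence $S\xi_{n-1}=\eta_{n-1}$.

*Step 3: conclusion.* By Steps 1 and 2, some $T=1+\kappa$ witnesses $(S_2)$. Since $J_1^*J_2=0$, the map
$$\Sigma:K_2\to B,\qquad \Sigma\big((b_{ij})\big)=\sum_{i,j}b_{ij},$$
is a \*-homomorphism. By spectral permanence $T^{-1}\in C^*(K_2,1)$, so $T^{-1}-1=-T^{-1}\kappa\in K_2$. Therefore $g=1+\Sigma(\kappa)$ is invertible.

We have $\kappa_{12}a=\kappa_{22}a=0$, since $ca=0$. The equation $T\xi_2=\eta_2$ gives $\kappa_{11}a=y-a$ and $\kappa_{21}a=0$. Thus $ga=y$. ∎

**Theorem 3.3.** *Let $B$ be simple and finite. Suppose that every nonzero hereditary subalgebra of $B$ contains a positive element $c$ such that $p\lhd c$ for some nonzero $p\in B_+$. Then $B$ has stable rank one.*

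*Proof.* Nonzero scalar multiples of elements of $1+B$ are dense in $\tilde B$. So it suffices to approximate a noninvertible $x=v|x|\in1+B$ by invertible elements. By finiteness, neither $|x|$ nor $|x^*|$ is invertible.

For $0<\varepsilon<1$ put
$$x_\varepsilon=(1-\varepsilon)^{-1}v(|x|-\varepsilon)_+\in1+B .$$
Since $x_\varepsilon\to x$ as $\varepsilon\to0$, it suffices to approximate $x_\varepsilon$.

Let $\phi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,\varepsilon/2]$ and to $0$ on $[\varepsilon,\infty)$. Then $\phi(|x|)$ and $\phi(|x^*|)$ lie in $B$. In an irreducible representation of $B$ they fix unit vectors $\zeta_1$ and $\zeta_2$ respectively: take vectors in the ranges of the nonzero elements $(\varepsilon/2-|x|)_+$ and $(\varepsilon/2-|x^*|)_+$. Kadison's transitivity theorem gives a unitary $u\in1+B$ with $u\zeta_1=\zeta_2$. Put
$$e_1=\phi(|x|),\qquad e_2=u^*\phi(|x^*|)u,\qquad e=\tfrac12(e_1+e_2).$$
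Then $x_\varepsilon e_1=0$ and $e_2u^*x_\varepsilon=0$. Also $\|e\|=1$, because $e\zeta_1=\zeta_1$.

Choose continuous functions $f,f':[0,1]\to[0,1]$ such that $f$ is $0$ on $[0,3/4]$ and $1$ on $[4/5,1]$, while $f'$ is $0$ on $[0,4/5]$ and $1$ on $[5/6,1]$. Put $b=f(e)$ and $d=f'(e)$, so that $db=d$. From $(1-e_i)^2\le2(1-e)$ we get $\|b(1-e_i)\|^2\le1/2$. Hence the elements
$$g_i=1-b(1-e_i)\in1+B\qquad(i=1,2)$$
are invertible. They satisfy $dg_i=de_i$.

It follows that $x'=g_2u^*x_\varepsilon g_1^*\in1+B$ satisfies $dx'=x'd=0$. The element $d$ acts as a unit on the nonzero algebra $\operatorname{her}((e-5/6)_+)$. Choose $c$ in this algebra and $p\ne0$ with $p\lhd c$. Since $B$ is simple, $p$ is full. By Proposition 3.2, $x'$ is a limit of invertible elements, and hence so is $x_\varepsilon$. ∎

## 4. Comparison with complements

**Lemma 4.1.** *In any C\*-algebra $B$, if $c,p\in B_+$ satisfy $(*)$, then $p\lhd c$.*

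*Proof.* Let $t=v|t|\in\overline{cBp}$ and $\varepsilon>0$. With $\delta=\varepsilon/2$, put
$$t_0=v(|t|-\delta)_+\in\overline{cBp},\qquad h=(1-|t^*|/\delta)_+\in\tilde B .$$
Then $\|t-t_0\|\le\delta$ and $ht_0=0$. The element $1-h$ is positive and lies in $C^*(tt^*)$, so
$$1-h\precsim tt^*\sim t^*t\precsim p .$$
From $c^2=c(1-h)c+chc$ we obtain $[c]\le[p]+[chc]$. By $(*)$, $p\precsim chc$.

Choose $r\in B$ with $\|r^*chcr-p\|<\varepsilon$. Replacing $r$ by $rp^{1/k}$ for large $k$, we may assume that $r\in\overline{Bp}$. Choose $\lambda>0$ with $\lambda\|cr\|<\delta$, and put
$$t'=t_0+\lambda cr\in\overline{cBp},\qquad s=\lambda^{-1}r^*ch .$$
Then $\|t-t'\|<\varepsilon$ and $st'=r^*chcr$. ∎

**Lemma 4.2.** *Suppose that $\operatorname{Cu}(B)$ has weak cancellation. Let $c,q\in B_+$ satisfy $2[q]\le[c]$, and let $p=(q-\delta)_+$ with $\delta>0$. Then $(*)$ holds. In particular, $p\lhd c$.*

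*Proof.* If $[c]\le[p]+z$, then $[p]+[p]\ll2[q]\le z+[p]$, so $[p]\le z$. ∎

### Proof of Theorem B

The implication (1)⇒(2) is (F4). The implication (3)⇒(1) follows from Lemma 4.1 and Theorem 3.3.

Assume (2). An infinite projection $e$ in a matrix algebra over $B$ would give a nonzero projection $f$ with $[f]+[e]=[e]\ll0+[e]$, contradicting weak cancellation. So $B$ is finite, by Lemma 2.1. The rest of (3) follows from (F2) and Lemma 4.2, taking $0<\delta<\|q\|$. ∎

### Proof of Corollary C

Elementary algebras have stable rank one, so assume that $B$ is non-elementary.

**(a) and (b).** In both cases there is an $n$ with the following property. For every hereditary subalgebra $D$, each tuple in $D^n$ can be approximated by tuples $(b_i)\in\tilde D^n$ for which $\sum s_ib_i=1$ for some $s_i\in\tilde D$.

In particular, for every nonzero projection $q\in B$, the algebra $qBq$ and its matrix algebras have finite stable rank. An infinite simple unital C\*-algebra contains two isometries with orthogonal ranges, so it has infinite stable rank [Ri, Proposition 6.5]. By Lemma 2.1, $B$ is finite.

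In a given nonzero hereditary subalgebra, use (F2) to choose $x_1,\dots,x_n$ with $x_i^*x_j=\delta_{ij}p$ and $p\neq0$. Let $x_i=v_ip^{1/2}$ be the polar decompositions. Put $c=\sum x_ix_i^*$ and $D=\operatorname{her}(p)$. We show that $p\lhd c$.

Any $t\in\overline{cBp}$ equals $\sum v_it_i$, where $t_i=v_i^*t\in D$. Choose $(b_i)$ close to $(t_i)$, and $(s_i)$, as above. Choose a positive contraction $e\in D$ with $t_ie$ close to $t_i$ for all $i$, and $pe$ close to $p$. Put
$$t'=\sum_i v_ib_ie\in\overline{cBp},\qquad s=\sum_i ps_iv_i^*\in B .$$
Then $t'$ is close to $t$, and $st'=pe$ is close to $p$. So $p\lhd c$, and Theorem 3.3 applies.

**(c).** We verify condition (3) of Theorem B. Given a nonzero $c\in B_+$, choose $q\ne0$ with $3[q]\le[c]$, and choose $\delta>0$ with $p=(q-\delta)_+\neq0$. Suppose that $[c]\le[p]+z$.

We first show that $z\ne0$. Otherwise $a=\min(2,2q/\delta)$ satisfies $a\oplus a\precsim p$. The element $e=(a-1)_+$ is a positive contraction with $ep=p$. By (F1) in $M_2(B)$, there are $x_1,x_2\in\overline{pB}$ with $x_i^*x_j=\delta_{ij}e$. Then $v=x_1+(1-e)^{1/2}$ is an isometry with $v^*x_2=0$. Since $x_2\ne0$, this contradicts finiteness.

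By simplicity and $[p]\ll[q]$, there is now $N\ge1$ with $[p]\le Nz$. From $3[p]\le[p]+z$, induction gives $(2k+1)[p]\le[p]+kz$ for all $k$. Hence $(2N+1)[p]\le2Nz$, and almost unperforation gives $[p]\le z$. ∎

## 5. Inclusions of finite index

The next lemma transfers smallness across an inclusion. Its last step is the excision argument of Akemann, Anderson and Pedersen [AAP].

**Lemma 5.1.** *Let $C\subseteq D$ be a unital inclusion, with $D$ simple and infinite-dimensional. Suppose there are a conditional expectation $F:D\to C$ and $\lambda>0$ such that $F(x)\ge\lambda x$ for all $x\in D_+$. Then for every nonzero $d\in D_+$ there is a nonzero $a\in C_+$ with $a\precsim d$ in $D$.*

*Proof.* Let $\varphi$ be a pure state of $C$, with support projection $q\in C^{**}\subseteq D^{**}$. Then $qC^{**}q=\mathbb Cq$. Let $(e_\mu)$ be an increasing approximate unit of the hereditary subalgebra
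$$\{a\in C:\varphi(a^*a)=\varphi(aa^*)=0\}.$$
It converges strongly to $1-q$. The elements $h_\mu=1-e_\mu$ have norm one, since $\varphi(h_\mu)=1$.

The normal conditional expectation $F^{**}$ satisfies the same inequality as $F$. If $r\le q$ is a nonzero projection in $D^{**}$, then $F^{**}(r)$ is a scalar multiple of $q$ that dominates $\lambda r$. Hence $F^{**}(r)\ge\lambda q$. So $q$ dominates at most $1/\lambda$ pairwise orthogonal nonzero projections, and it is a finite sum of minimal projections of $D^{**}$.

Consequently $q$ lies in a direct summand $\bigoplus_{k=1}^m\mathcal B(H_k)$ of $D^{**}$ given by pairwise inequivalent irreducible representations $\pi_k$ of $D$. Its components $q_k$ have finite rank.

Each $\pi_k(d)$ has infinite rank, since $D$ is simple, unital and infinite-dimensional. So there are $y_k\in\mathcal B(H_k)$ with $q_ky_k^*\pi_k(d)y_kq_k=q_k$. By Kadison's transitivity theorem for inequivalent representations, there is $y\in D$ with $\pi_k(y)q_k=y_kq_k$ for all $k$. The self-adjoint element $b=y^*dy-1$ then satisfies $qbq=0$.

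Suppose that $\|h_\mu bh_\mu\|\ge1/2$ for all $\mu$. Choose states $\psi_\mu$ of $D$ with $|\psi_\mu(h_\mu bh_\mu)|\ge1/2$. Let $\omega$ be a weak\* cluster point of the positive functionals $\psi_\mu(h_\mu\,\cdot\,h_\mu)$. Then $|\omega(b)|\ge1/2$. For each fixed $\nu$ we have $\|e_\nu h_\mu\|\to0$, so $\omega(e_\nu)=0$. Thus $\omega(1-q)=0$, and $\omega(b)=\omega(qbq)=0$, a contradiction.

So $\|h_\mu y^*dyh_\mu-h_\mu^2\|<1/2$ for some $\mu$. By (F1), the nonzero element $a=(h_\mu^2-1/2)_+\in C$ satisfies $a\precsim d$. ∎

A conditional expectation $E:B\to A$ has *finite Watatani index* if it has a *quasi-basis*. This means that there are $u_1,\dots,u_n\in B$ with
$$b=\sum_iu_iE(u_i^*b)\qquad(b\in B).$$
Let $u$ be the row $(u_1,\dots,u_n)$, and define
$$\pi(b)=\big(E(u_i^*bu_j)\big)_{i,j}\in M_n(A),\qquad \rho(b)=\big(E(bu_j)\big)_j\in M_{1,n}(A).$$
The quasi-basis identity and its adjoint show that $\pi$ is a \*-homomorphism. They also give, for $a\in A$ and $b,b'\in B$,
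$$\rho(abb')=a\rho(b)\pi(b'),\qquad \rho(b)u^*=b,\qquad \pi(b)u^*=u^*b,\qquad \rho(1)\rho(1)^*=1. \tag{5.1}$$
In particular $b=\rho(1)\pi(b)u^*$, so $\pi$ is injective.

The algebra $B_1=\pi(1)M_n(A)\pi(1)$ is Watatani's basic construction. Its corner cut out by the projection $\rho(1)^*\rho(1)$ is isomorphic to $A$. We use three known facts.

**(W1)** There is $\lambda>0$ with $E(x)\ge\lambda x$ for all $x\in B_+$ [Wt, Proposition 2.1.5].

**(W2)** The dual conditional expectation $B_1\to\pi(B)$ has finite Watatani index [Wt, Proposition 1.6.6 and Section 2.3].

**(W3)** If $A$ is simple, then $B$ is a finite direct sum of simple C\*-algebras [Iz, Theorem 3.3].

### Proof of Theorem A

Suppose first that $A$ is simple and has stable rank one. If $A$ is finite-dimensional, so is $B$. Assume therefore that $A$ is infinite-dimensional.

*Reduction to simple $B$.* Let $z$ be the unit of one of the summands in (W3). Then $E(z)$ is central in $A$, so by (W1) it is a scalar $\mu>0$. The map $b\mapsto\mu^{-1}E(b)z$ is a conditional expectation of $Bz$ onto $Az\cong A$, with quasi-basis $(\mu^{1/2}u_iz)_i$. So we may assume that $B$ is simple.

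The algebra $B$ is finite, because it embeds unitally in $B_1$, which has stable rank one. We verify the remaining hypothesis of Theorem 3.3.

*Choice of $c$.* Let $d\in B_+$ be nonzero. By (W1), Lemma 5.1 and (F1), there are a nonzero $c\in A_+$ and $x\in B$ with $x^*x=c$ and $xx^*\in\overline{dBd}$. By (3.1), it suffices to find a nonzero $p\in B_+$ with $p\lhd c$ in $B$.

*Choice of $p$.* By (F2), there is a nonzero $c_0\in A_+$ with $2[c_0]\le[c]$ in $\operatorname{Cu}(A)$. Since $M_n(A)$ is simple, there is a nonzero element
$$y\in\pi(1)M_n(A)(c_0\otimes e_{11}).$$
Then $yy^*\in B_1$, and $[yy^*]\le[c_0]$ in $\operatorname{Cu}(A)$.

The algebra $B_1$ is simple and infinite-dimensional. By (W2) and (W1), Lemma 5.1 applies to $\pi(B)\subseteq B_1$. It gives a nonzero $q\in B_+$ with $\pi(q)\precsim yy^*$. Thus $2[\pi(q)]\le[c]$ in $\operatorname{Cu}(A)$. Choose $\delta>0$ with $p=(q-\delta)_+\ne0$. By (F4) and Lemma 4.2,
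$$\pi(p)\lhd c\otimes e_{11}\quad\text{in }M_n(A). \tag{5.2}$$

*Proof that $p\lhd c$ in $B$.* Let $t\in\overline{cBp}$ and $\varepsilon>0$. By (5.1), the row $\rho(t)$ lies in $\overline{cM_{1,n}(A)\pi(p)}$. Regard rows as matrices supported in the first row. Then (5.2) gives a row $\theta\in\overline{cM_{1,n}(A)\pi(p)}$ and a column $\sigma\in M_{n,1}(A)$ with
$$\|\theta-\rho(t)\|<\varepsilon,\qquad\|\sigma\theta-\pi(p)\|<\varepsilon .$$
Put $t'=\theta u^*$ and $s=\rho(1)\sigma$. Since $\pi(p)u^*=u^*p$, we have $t'\in\overline{cBp}$. By (5.1),
$$t'-t=(\theta-\rho(t))u^*,\qquad st'-p=\rho(1)\big(\sigma\theta-\pi(p)\big)u^* .$$
Both have norm at most $\varepsilon\|u\|$. Hence $p\lhd c$, and Theorem 3.3 shows that $B$ has stable rank one.

*The other direction.* Suppose that $B$ is simple and has stable rank one. By (W2), the case just proved applies to $\pi(B)\subseteq B_1$. So $B_1$ has stable rank one, and so does its corner $A$.

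*Finite groups.* The canonical unitaries of $A\rtimes_\alpha G$ form a quasi-basis for the canonical expectation onto $A$. So $A\rtimes_\alpha G$ has stable rank one. The algebra $A^\alpha$ is isomorphic to the corner cut out by the average of these unitaries, so it has stable rank one too. ∎

## 6. An AF counterexample

We use two known theorems.

* An extension of an AF algebra by an AF algebra is AF [Br].
* Let $\varphi$ be a minimal homeomorphism of the Cantor set $\Omega$. Let $\sigma$ be a homeomorphism of order two with $\sigma\varphi\sigma=\varphi^{-1}$. If $\sigma$ or $\varphi\sigma$ has a fixed point, then the crossed product of $C(\Omega)$ by the resulting action of $D_\infty=\mathbb Z\rtimes\mathbb Z/2$ is AF [BEK, Theorem 3.5]. The odometer case, which is the one we need, is due to Kumjian [Ku].

That nonminimal zero-dimensional systems can give stable rank two was observed by Poon [Po]. We construct such a system with a flip whose dihedral crossed product is AF.

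### Proof of Theorem D

Let $\Omega$ be the group of 2-adic integers. In $\Omega\times[-\infty,\infty]$ consider the pairwise distinct points
$$x_n^{\pm}=\big(n,\ \pm(n+\tfrac12)\big),\qquad n\in\mathbb Z .$$
Let $O$ be the set of these points, and put
$$X=O\cup\big(\Omega\times\{-\infty,\infty\}\big).$$
Only finitely many points of $O$ have second coordinate in any given bounded interval. So $X$ is compact, metrizable and totally disconnected, and the points of $O$ are isolated.

Define bijections of $X$ by
$$\varphi(\omega,\pm\infty)=(\omega+1,\pm\infty),\qquad \varphi(x_n^\pm)=x_{n+1}^\pm,\qquad \sigma(\omega,t)=(-1-\omega,t).$$
The map $\varphi$ adds $1$ to the first coordinate and changes a finite second coordinate by $\pm1$, so it is a homeomorphism. We have $\sigma(x_n^\pm)=x^{\mp}_{-1-n}$, $\sigma^2=\mathrm{id}$ and $\sigma\varphi\sigma=\varphi^{-1}$. Thus $D_\infty$ acts on $X$, and it acts freely and transitively on $O$.

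Put $A=C(X)\rtimes D_\infty$. There is an exact sequence
$$0\to\mathcal K(\ell^2(D_\infty))\to A\to\big(C(\Omega)\rtimes D_\infty\big)^{\oplus2}\to0 .$$
On $\Omega$, the map $\varphi$ is the odometer, and $\varphi\sigma(\omega)=-\omega$ fixes $0$. By the two theorems above, $A$ is AF.

Put $B=C(X)\rtimes_\varphi\mathbb Z$, so that $A=B\rtimes\mathbb Z/2$. Let $\alpha$ be the dual action of $\mathbb Z/2$ on $A$. Then $A^\alpha=B$, and Takai duality gives $A\rtimes_\alpha\mathbb Z/2\cong M_2(B)$.

The set $X'=X\setminus\{x_n^-:n\in\mathbb Z\}$ is closed and $\varphi$-invariant. Its clopen subset $W=\{(\omega,t)\in X':t>0\}$ satisfies
$$\varphi(W)=W\setminus\{x_0^+\}.$$
So $1_W$ is an infinite projection in the quotient $C(X')\rtimes\mathbb Z$ of $B$. By (F3), neither $B$ nor $M_2(B)$ has stable rank one. Finally, [Ri, Theorems 6.1 and 7.1] give
$$\operatorname{sr}(M_2(B))\le\operatorname{sr}(B)\le\operatorname{sr}(C(X))+1=2 .$$
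Hence both algebras have stable rank two. ∎
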